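\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\journal{~}

\begin{document}

\begin{frontmatter}

\title{On the Optimal Interior and Boundary Regularity for Convex Fully Nonlinear Elliptic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $C^{2,\alpha}$ estimates of Evans and Krylov are optimal, in the sense that $\alpha$ can be arbitrarily small. For the Bellman equation with two constant coefficient operators, this happens at interior points when $n\ge4$, and at a flat boundary with zero data when $n\ge 2$. For Pucci's equation with any fixed $\Lambda>\lambda$, the exponent decays exponentially with the dimension. The interior theory in the plane is different. There, solutions of every convex uniformly elliptic equation are $C^{2,\alpha}$ for all $\alpha<1/2$, whatever the ellipticity constants, although they need not be $C^{2,1}$. We also find the sharp exponent for Pucci's equation in the plane.
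\end{abstract}

\end{frontmatter}

\section{Introduction}\label{S1}

We are concerned with the best regularity, at interior and at boundary points, of viscosity solutions of
\begin{equation}\label{eq}
F(D^2u)=0\quad\mbox{in }\Omega\subset\R^n,
\end{equation}
where $F$ is convex and uniformly elliptic with constants $\lambda\le\Lambda$. The main examples are the Bellman equation $\max_iL_iu=0$ and Pucci's equation $\M^+(D^2u)=0$. Concave operators are covered by changing $u$ to $-u$.

Our starting point is the work of Wu, Lian and Zhang \cite{WLZ}. They prove that functions in the Pucci class are differentiable at a boundary point under weak geometric conditions, and they point out that this is more than one can have in the interior. Their argument rests on Krylov's $C^{1,\alpha}$ estimate at a flat boundary \cite{Kr2}. One order higher, solutions of \eqref{eq} are $C^{2,\alpha}$ at smooth boundary points \cite{Kr2,SS,LZ}, and they are $C^{2,\alpha}$ in the interior by the theorem of Evans \cite{Ev} and Krylov \cite{Kr1}. In all these results $\alpha$ comes from iterating a Harnack inequality, so it is small and depends on $n$ and $\Lambda/\lambda$. One wants to know whether this is a defect of the method.

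Without convexity it is not. The interior exponent can be arbitrarily small in the $C^\alpha$ estimate for the Pucci class (Safonov \cite{Sa}) and in the $C^{1,\alpha}$ estimate for general $F$ (Nadirashvili and Vl\u{a}du\c{t} \cite{NV}). For convex $F$ the question has remained open. Solutions are smooth if $F$ is smooth. For the maximum of two linear operators, Caffarelli, De Silva and Savin \cite{CDS} proved $C^{2,1}$ regularity in the plane. Fern\'andez-Real and Ros-Oton \cite[Chapter 4]{FR} list as open problems the optimal regularity for Bellman equations and the extension of \cite{CDS} to higher dimensions.

Our first three theorems show that the exponent does degenerate. For $(x,y)\in\R^m\times\R^m$ and $0<\eta<1$, put
\begin{equation}\label{L12}
L_1=\Delta_x+\eta\Delta_y,\qquad L_2=\eta\Delta_x+\Delta_y .
\end{equation}

\begin{theorem}\label{T1}
Let $m\ge2$ and $0<\eta<1$. The equation
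\[
\max(L_1u,L_2u)=0\quad\mbox{in }\R^{2m}
\]
has a nonzero $C^2$ solution which is homogeneous of degree $2+\alpha$. Here $\alpha>0$ depends continuously on $\eta$, tends to $2$ as $\eta\to1$, and for $\eta\le1/2$ satisfies
\begin{equation}\label{rate}
\alpha\le\frac{C}{\log(1/\eta)}\quad(m=2),\qquad \alpha\le C(m)\,\eta^{(m-2)/2}\quad(m\ge3).
\end{equation}

In particular, for every $n\ge4$ and every $\alpha\in(0,1)$, some Bellman equation with two operators in $\R^n$ has a solution which is not $C^{2,\alpha'}$ at $0$ for any $\alpha'>\alpha$.
\end{theorem}

\begin{remark}
As in Brezis and Evans \cite{BE} and in \cite{CDS}, the function $v=(L_1-L_2)u$ solves the two-phase problem $L_1v^+=L_2v^-$. So solutions of that problem need not be Lipschitz. Disjoint cones carrying positive solutions of degree less than one, for two different constant coefficient operators, appear in the work of Soave and Terracini \cite{ST}. To solve the Bellman equation one must also match the two phases across the interface.
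\end{remark}

\begin{theorem}\label{T2}
Let $\eta=\lambda/\Lambda<1$ and $m=\lfloor n/2\rfloor$. Suppose that
\[
\alpha_0:=\frac{8}{\eta(1-\eta)}\exp\Big(-\frac{3}{32}\,\eta(1-\eta)^2m\Big)\le1 .
\]

Then $\M^+(D^2u)=0$ has a nonzero solution in $\R^n$ which is homogeneous of degree $2+\alpha$ for some $\alpha\in(0,\alpha_0)$.
\end{theorem}

\begin{remark}
Thus no fixed ratio $\Lambda/\lambda>1$, however close to $1$, gives a H\"older exponent for $D^2u$ that is independent of the dimension. The constants in $\alpha_0$ are not optimized.
\end{remark}

\begin{theorem}\label{T3}
Let $0<\alpha<1$ and $\eta=\cot^2\frac{\pi}{2+2\alpha}$. The problem
\[
\left\{\begin{aligned}
&\max(u_{11}+\eta u_{22},\ \eta u_{11}+u_{22})=0&&\mbox{in }\{x_1+x_2>0\};\\
&u=0&&\mbox{on }\{x_1+x_2=0\}
\end{aligned}\right.
\]
has a nonzero solution, $C^2$ up to the boundary, which is homogeneous of degree $2+\alpha$.
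\end{theorem}

The next two theorems are regularity results in the plane.

\begin{theorem}\label{T4}
Let $n=2$, let $F$ be convex and uniformly elliptic, and let $u$ be a bounded viscosity solution of $F(D^2u)=0$ in $B_1$.

Then, for every $0<\alpha<1/2$,
\[
\|u\|_{C^{2,\alpha}(B_{1/2})}\le C(\lambda,\Lambda,\alpha)\big(\|u\|_{L^\infty(B_1)}+|F(0)|\big).
\]
On the other hand, a Bellman equation with three operators in $\R^2$ has a nonzero solution which is homogeneous of degree $2+\frac{\arctan2}{\arctan3}=2.886\ldots$
\end{theorem}

\begin{remark}
The point is that the range of $\alpha$ does not depend on $\Lambda/\lambda$. The exponent in Nirenberg's planar theorem \cite{Ni}, which needs no convexity, tends to $0$ as $\Lambda/\lambda\to\infty$. The example shows that the $C^{2,1}$ theorem of \cite{CDS} does not extend to three operators.
\end{remark}

\begin{theorem}\label{T5}
Let $n=2$ and $\lambda<\Lambda$, and define $\alpha_P>1$ by
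\[
\frac{\alpha_P^2}{1+\alpha_P}=\frac{(\Lambda+\lambda)^2}{8\lambda\Lambda}.
\]

Then every solution of $\M^+(D^2u)=0$ is locally $C^{2+\alpha}$ for all noninteger $\alpha<\alpha_P$, and in particular is $C^3$. There is a solution which is not $C^{2+\alpha}$ for any $\alpha>\alpha_P$.
\end{theorem}

Homogeneous solutions of Pucci's equation in planar cones were studied by Leoni \cite{Le}. Theorem \ref{T5} concerns arbitrary solutions.

To summarize, let $\alpha_{\rm int}(n)$ be the supremum of those $\alpha\in[0,1]$ for which all solutions of all convex uniformly elliptic equations in dimension $n$ are locally $C^{2,\alpha}$. Define $\alpha_{\rm bd}(n)$ in the same way, for pointwise regularity at a flat boundary with zero data. Adding dummy variables to our examples, we obtain

\begin{corollary}
We have $\alpha_{\rm bd}(n)=0$ for $n\ge2$ and $\alpha_{\rm int}(n)=0$ for $n\ge4$, while
\[
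1/2\le\alpha_{\rm int}(2)<0.89,\qquad \alpha_{\rm int}(3)<0.89 .
\]
\end{corollary}

The idea behind the examples is the following. Where $L_1u=0$, the function $-L_2u$ is a nonnegative $L_1$-harmonic function. We take this region to be the cone $\{|y|<|x|\}$. In the coordinates that turn $L_1$ into the Laplacian, the cone fills all of space except a thin neighborhood of a subspace of codimension $m$. If $m\ge2$ this subspace is polar, so $-L_2u$ has degree close to $0$. The same is true of the opposite cone and $L_2$, and the symmetry $x\leftrightarrow y$ matches the two phases. For Pucci's equation the ansatz is the same, and concentration in high dimensions takes the place of a small $\eta$.

For the planar estimates, we blow down to a homogeneous $F$ and regard $x$ as a function of $D^2u$. This hodograph transform gives a linear equation, and the possible growth rates of $D^2u$ are reciprocals of eigenvalues of a periodic first order system. Convexity of $F$ gives one coefficient of the system a sign. A comparison of phases, in the spirit of the eigenvalue ratio bounds of Ashbaugh and Benguria \cite{AB}, then bounds the relevant eigenvalue by $2$.

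We add two comments. First, for convex equations in the plane the relation noted in \cite{WLZ} is reversed: the boundary regularity can be much worse than the interior regularity. The solutions of the equation in Theorem \ref{T3} are $C^{2,1}$ inside by \cite{CDS}. Second, we do not determine the value of $\alpha_{\rm int}(2)$, nor whether $\alpha_{\rm int}(3)>0$, nor whether $C^{2,1}$ regularity holds for two operators when $n=3$.

Section \ref{SP} collects notation and basic facts. Theorems \ref{T1} and \ref{T3} are proved in Section \ref{S3}, Theorem \ref{T2} in Section \ref{S4}, and Theorems \ref{T4} and \ref{T5} in Section \ref{S5}.

\section{Preliminaries}\label{SP}

\subsection{Notations and notions}

We write $B_r(x)$ for an open ball and $B_r=B_r(0)$. For a symmetric matrix $M$ with eigenvalues $\lambda_i$,
\[
\M^+(M)=\sum_i\max(\Lambda\lambda_i,\lambda\lambda_i),\qquad \M^-(M)=-\M^+(-M).
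\]
The operator $F$ is uniformly elliptic if
\[
\M^-(M-N)\le F(M)-F(N)\le\M^+(M-N)
\]
for all $M,N$. Solutions are understood in the viscosity sense \cite{CC}. Homogeneous always means positively homogeneous. For noninteger $\alpha$, $C^{2+\alpha}$ is the usual H\"older class.

\begin{definition}
For $0<\alpha\le1$, a function $u$ is $C^{2,\alpha}$ at $0$ if $|u(x)-P(x)|\le C|x|^{2+\alpha}$ near $0$ in its domain, for some polynomial $P$ of degree at most $2$.
\end{definition}

Let $u\not\equiv0$ be continuous and homogeneous of degree $2+\alpha$ on $\R^n$ or on a closed half space, with $0<\alpha<1$. Then $u$ is not $C^{2,\alpha'}$ at $0$ for any $\alpha'>\alpha$, since homogeneity would force first $P=0$ and then $u=0$.

A solution of a Bellman equation remains one in higher dimensions if we add the Laplacian in the new variables to each operator. A solution of Pucci's equation remains one without any change.

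In the plane we identify $x$ with $z=x_1+ix_2$. We write $J$ for the rotation by $\pi/2$, and
\[
k=\frac{\Lambda-\lambda}{\Lambda+\lambda}\in[0,1).
\]
Finally, $\mathcal H$ is the set of concave functions $h:\C\to\R$ with Lipschitz constant at most $k$.

\subsection{Basic lemmas}

We first record the known results that we use.

\begin{lemma}[{\cite[Theorem 6.6]{CC}}]\label{EK}
Let $F$ be convex and uniformly elliptic, and let $u$ be a bounded solution of $F(D^2u)=0$ in $B_1$. Then $u\in C^{2,\gamma}_{\rm loc}(B_1)$ and
\[
\|u\|_{C^{2,\gamma}(B_{3/4})}\le C\big(\|u\|_{L^\infty(B_1)}+|F(0)|\big),
\]
where $\gamma>0$ and $C$ depend only on $n,\lambda,\Lambda$.
\end{lemma}

We also use that a $W^{2,\infty}_{\rm loc}$ function satisfying \eqref{eq} almost everywhere is a viscosity solution \cite{CCKS}.

\begin{lemma}[{\cite[Chapters 3 and 5]{AIM}}]\label{QR}
Let $f\in W^{1,2}_{\rm loc}$ be quasiregular, that is, $|f_{\bar z}|\le k|f_z|$ almost everywhere.
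\begin{enumerate}
\item[(i)] If $f$ is defined in $B_1$, then
\[
\|\nabla f\|_{L^2(B_{1/2})}+\|f\|_{C^\gamma(B_{1/2})}\le C\|f\|_{L^\infty(B_1)},
\]
where $\gamma>0$ and $C$ depend only on $k$. The zeros of $f$ are isolated unless $f\equiv0$.
\item[(ii)] If $f$ is defined in $\C$, then $f=P\circ\chi$. Here $P$ is entire, and $\chi$ is an orientation preserving homeomorphism of $\C$ with $\chi,\chi^{-1}\in W^{1,2}_{\rm loc}$ and $c|z|^{1/K}\le|\chi(z)|\le C|z|^K$ for large $|z|$, for some $K\geq 1$.
\end{enumerate}
\end{lemma}

The next lemma is used for the examples.

\begin{lemma}\label{DR}
Let $u(x,y)=v(r,s)$, where $x,y\in\R^m$, $m\ge1$, $r=|x|>0$, $s=|y|>0$ and $v\in C^2$.
\begin{enumerate}
\item[(i)] The eigenvalues of $D^2u$ are those of $D^2v$, together with $v_r/r$ and $v_s/s$, each repeated $m-1$ times.
\item[(ii)] If $v$ is homogeneous of degree $\beta$, then
\[
r(\Delta_xu-\Delta_yu)=(\beta+m-2)(v_r-v_s)\quad\mbox{on }\{r=s\}.
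\]
\item[(iii)] If a function is $C^2$ up to a line in the plane and has zero normal derivative there, then its even reflection is $C^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (iii) are elementary. Euler's identity for $v_r$ and for $v_s$ gives $r(v_{rr}-v_{ss})=(\beta-1)(v_r-v_s)$ on $\{r=s\}$. Since $\Delta_xu=v_{rr}+(m-1)v_r/r$, and similarly for $\Delta_y u$, part (ii) follows.
\end{proof}

In the plane we put the equation in complex form.

\begin{lemma}\label{CF}
Let $n=2$ and let $F$ be convex and uniformly elliptic. For $C^2$ functions, \eqref{eq} is equivalent to
\begin{equation}\label{ceq}
u_{z\bar z}=h(u_{zz})
\end{equation}
for some $h\in\mathcal H$. If $F=\M^+$, then $h(\xi)=-k|\xi|$. For every $h\in\mathcal H$ and every $C^2$ solution of \eqref{ceq}, the function $f=u_{zz}$ is quasiregular.
\end{lemma}

\begin{proof}
Each symmetric matrix $M$ corresponds to a pair $(w,\xi)\in\R\times\C$ through
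\begin{equation}\label{form}
Mx\cdot x=2\big(w|z|^2+\re(\xi z^2)\big).
\end{equation}
Its eigenvalues are $2(w\pm|\xi|)$, and $D^2u$ corresponds to $(u_{z\bar z},u_{zz})$. By ellipticity, $\{F\le0\}=\{w\le h(\xi)\}$ for some function $h$, which is concave because this set is convex. If $F(M)=F(N)=0$, then $\M^-(M-N)\le0\le\M^+(M-N)$. This says that $h$ is $k$-Lipschitz. The formula for $\M^+$ is immediate.

Let $g$ be a difference quotient of $u_z$. Then $g\in C^1$ and $|g_{\bar z}|\le k|g_z|$ by \eqref{ceq}. These quotients are locally uniformly bounded, so Lemma \ref{QR}(i) gives $f\in W^{1,2}_{\rm loc}$. Hence
\[
|f_{\bar z}|=|\partial_z(h\circ f)|\le\tfrac k2\big(|f_z|+|f_{\bar z}|\big),
\]
and so $|f_{\bar z}|\le k|f_z|$.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T3}}\label{S3}

Both proofs use the identity
\begin{equation}\label{key}
L_2u=-(\eta^{-1}-\eta)\,\Delta_xu\qquad\mbox{wherever }L_1u=0 .
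\end{equation}
We begin with the boundary example, where everything is explicit.

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
Here $m=1$ and $(x,y)=(x_1,x_2)$. Put $\theta_0=\pi/(2+2\alpha)\in(\pi/4,\pi/2)$, so that $\tan\theta_0=\eta^{-1/2}$. Write
\[
\zeta=x_1+i\eta^{-1/2}x_2=\rho e^{i\theta}.
\]
The sector $S=\{|x_2|\le x_1\}$ becomes $\{|\theta|\le\theta_0\}$. In $S$ define
\[
u=\im\big(e^{i\alpha\theta_0}\bar\zeta^{\,2+\alpha}\big)=\rho^{2+\alpha}\sin\big(\alpha\theta_0-(2+\alpha)\theta\big).
\]
Then $L_1u=0$, and $u=0$ on the ray $\theta=-\theta_0$, which lies on $\{x_1+x_2=0\}$. Moreover,
\[
u_{11}=(2+\alpha)(1+\alpha)\rho^\alpha\sin\big(\alpha(\theta_0-\theta)\big)\ge0\quad\mbox{in }S .
\]
By \eqref{key}, $L_2u\le0$ in $S$, so the equation holds there.

On the diagonal $\theta=\theta_0$ we have $u_{11}=0$, and hence $u_{22}=0$. Lemma \ref{DR}(ii) gives $u_1=u_2$ there. So the extension of $u$ by $u(x_1,x_2)=u(x_2,x_1)$ is $C^2$ in the closed half plane; at the origin this follows from homogeneity. The reflection exchanges $L_1$ and $L_2$, so the equation and the boundary condition hold everywhere.
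\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Let $r=|x|$ and $s=|y|$. For $\beta>0$ define
\[
h_\beta(x,y)=r^\beta\,{}_2F_1\Big(-\frac\beta2,\ 1-\frac{\beta+m}2;\ \frac m2;\ -\frac{s^2}{\eta r^2}\Big),\qquad x\ne0 .
\]
The hypergeometric function is analytic on $(-\infty,1)$, so $h_\beta$ is analytic on $\{x\ne0\}$. A series $\sum_jc_jr^{\beta-2j}s^{2j}$ is $L_1$-harmonic exactly when
\[
(\beta-2j)(\beta-2j+m-2)\,c_j+\eta(2j+2)(2j+m)\,c_{j+1}=0\quad\mbox{for all }j\ge0 .
\]
Therefore $L_1h_\beta=0$. Also, near $\{y=0,\ x\ne0\}$, every $L_1$-harmonic function which depends only on $r,s$ and is homogeneous of degree $\beta$ is a multiple of $h_\beta$. Applying this to $\Delta_xh_{2+\alpha}$ and evaluating at $y=0$, we get
\begin{equation}\label{lower}
\Delta_xh_{2+\alpha}=(2+\alpha)(m+\alpha)\,h_\alpha\qquad(\alpha>0).
\end{equation}

We now choose $\alpha$. In the variables $(x,\eta^{-1/2}y)$ the operator $L_1$ is the Laplacian, and the cone $\{s<r\}$ meets the unit sphere in
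\[
\Sigma=\{|x|>\varepsilon\}\cap\mathbb S^{2m-1},\qquad \varepsilon=\sqrt{\eta/(1+\eta)} .
\]
This set is connected because $m\ge2$. Let $\alpha>0$ be such that $\alpha(\alpha+2m-2)$ is its first Dirichlet eigenvalue. The first eigenfunction is positive and simple, hence invariant under $O(m)\times O(m)$. Its extension of degree $\alpha$ is therefore a multiple of $h_\alpha$. Thus
\begin{equation}\label{pos}
h_\alpha>0\ \mbox{ in }\{s<r\},\qquad h_\alpha=0\ \mbox{ on }\{s=r>0\}.
\end{equation}

Set $u=h_{2+\alpha}$ in $\{s\le r\}$. By \eqref{key}, \eqref{lower} and \eqref{pos}, $L_2u\le0=L_1u$ in this set. On $\{s=r\}$ we have $\Delta_xu=0$, and hence $\Delta_yu=0$. By Lemma \ref{DR}(ii) and (iii), the extension of $u$ by $u(x,y)=u(y,x)$ is $C^2$ away from the origin. It is $C^2$ at the origin by homogeneity, and it solves the equation in $\R^{2m}$ by symmetry.

It remains to estimate $\alpha$. The eigenvalue depends continuously on $\eta\in(0,1]$. For $\eta=1$ the eigenfunction is $|x|^2-|y|^2$, so $\alpha=2$. Let $\eta\le1/2$. On the sphere, the distribution of $|x|$ has density at most $Ct^{m-1}$ at $t\in(0,1)$. We use the test functions
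\[
\frac{\log(|x|/\varepsilon)}{\log(1/\varepsilon)}\quad(m=2),\qquad \min\Big(1,\frac{|x|}{\varepsilon}-1\Big)\quad(m\ge3).
\]
Their $L^2(\Sigma)$ norms are bounded below. Their Dirichlet integrals are at most $C/\log(1/\varepsilon)$ and $C\varepsilon^{m-2}$, respectively. This proves \eqref{rate}.

By continuity, every $\alpha\in(0,1)$ occurs for some $\eta$. Taking $m=2$ and adding dummy variables gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

We may assume that $n=2m$, $\Lambda=1$ and $\lambda=\eta$. Put $\phi(\sigma)=\max(\sigma,\eta\sigma)$. Since $\alpha_0\le1$ and $\eta(1-\eta)\le1/4$, we have $m\eta\ge16$.

For $0<t\le1$, $\rho\in\R$ and $0\le\alpha\le1$, let $e=(\sqrt t,-1)$ and define $W=W(t,\rho,\alpha)$ by
\begin{equation}\label{W}
(m-1)\big(\phi(\rho)-\eta\big)+\M^+\big((1+\alpha)\diag(\rho,-1)+W\,e\otimes e\big)=0 .
\end{equation}
At $W=0$ the left side equals $(m+\alpha)(\phi(\rho)-\eta)$. It increases in $W$ with slope between $\eta(1+t)$ and $1+t$. Hence $W$ is well defined, continuous and Lipschitz in $\rho$, and
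\begin{equation}\label{Wb}
W=\kappa\,(m+\alpha)\big(\eta-\phi(\rho)\big)\qquad\mbox{with }\ \tfrac12\le\kappa\le\tfrac1\eta .
\end{equation}
We first solve an ordinary differential equation by shooting.

\begin{lemma}\label{ODE}
There exists $\alpha\in(0,\alpha_0)$ such that the solution of
\begin{equation}\label{ric}
2t\rho'=(\rho-t)\,W(t,\rho,\alpha)-\alpha\rho,\qquad\rho(1)=-1,
\end{equation}
exists on $(0,1]$ and satisfies $\eta/2\le\rho<\eta$ on $(0,\eta/4)$.
\end{lemma}

\begin{proof}
Let $\alpha\in[0,\alpha_0]$. We follow the solution as $t$ decreases from $1$. By \eqref{Wb}, $W\ge m\eta/4\ge4$ when $\rho\le\eta/2$. This gives three observations.
\begin{enumerate}
\item[(a)] At $\rho=-1$ we have $\rho'<0$. So $\rho\ge-1$, and the solution exists as long as $\rho\le\eta$.
\item[(b)] At $\rho=\eta$ we have $2t\rho'=-\alpha\eta$. If $\alpha>0$, the level $\eta$ can only be reached transversally. If $\alpha=0$, the constant $\eta$ is a solution, so this level is never reached.
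\item[(c)] At $\rho=\eta/2$ and $t\le\eta/4$ we have $2t\rho'\ge\eta-\eta/2>0$. So if $\rho<\eta/2$ at some $t<\eta/4$, the same holds for all smaller $t$.
\end{enumerate}

Let $I^+$ be the set of $\alpha$ for which $\rho$ reaches $\eta$. Let $I^-$ be the set of $\alpha$ for which, before reaching $\eta$, the solution satisfies $\rho<\eta/2$ at some $t<\eta/4$. By (b), (c) and continuous dependence, these sets are disjoint and relatively open in $[0,\alpha_0]$. If $\alpha$ belongs to neither, the solution has the required properties. So it suffices to prove that $0\in I^-$ and $\alpha_0\in I^+$. Put $d=\eta-\rho$.

Suppose that $0\notin I^-$, and take $\alpha=0$. Then $0<d\le\eta/2$ on $(0,\eta/4)$. On that interval
\[
2td'=-(\rho-t)W\le-\frac{m\eta}{8}\,d .
\]
Hence $d\to\infty$ as $t\to0$, which is a contradiction.

Suppose that $\alpha_0\notin I^+$, and take $\alpha=\alpha_0$. Then $d>0$ on $[\eta,1]$. Since $\eta-\phi(\rho)\ge\eta d$, we have $W\ge m\eta d/2$. Thus on $[\eta,1]$,
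\[
2td'=(t-\eta+d)W+\alpha_0\eta-\alpha_0d\ \ge\ \frac{m\eta}2(t-\eta)\,d+\alpha_0\eta-d .
\]
The positive function $D=\sqrt t\,d$ therefore satisfies
\[
D'\ge\frac{m\eta}4(t-\eta)D+\frac{\alpha_0\eta}2 .
\]
The second term gives $D\big(\frac{1+\eta}2\big)\ge\alpha_0\eta(1-\eta)/4$. Using the first term on $[\frac{1+\eta}2,1]$, we get
\[
D(1)\ge\frac{\alpha_0\eta(1-\eta)}4\exp\Big(\frac3{32}\,m\eta(1-\eta)^2\Big)=2 .
\]
This contradicts $D(1)=1+\eta$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Take $\alpha$ and $\rho$ from Lemma \ref{ODE}, and write $W$ for $W(t,\rho(t),\alpha)$. Define $Q>0$ on $(0,1]$ by $2t(\log Q)'=\alpha-W$ and $Q(1)=1$. Set
\[
p=\rho Q,\qquad q=-Q,\qquad w=WQ .
\]
By \eqref{ric},
\begin{equation}\label{pq}
2p'=-w,\qquad 2tq'=w+\alpha q,\qquad p(1)=q(1)=-1 .
\end{equation}
For $0<s\le r$, let $t=s^2/r^2$ and
\[
v(r,s)=\frac{r^{2+\alpha}}{2+\alpha}\big(p(t)+tq(t)\big).
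\]
From \eqref{pq} we obtain $(p+tq)'=(1+\alpha/2)q$, and then
\begin{equation}\label{hess}
\frac{v_r}r=r^\alpha p,\qquad\frac{v_s}s=r^\alpha q,\qquad D^2v=r^\alpha\big((1+\alpha)\diag(p,q)+w\,e\otimes e\big).
\end{equation}

Let $u(x,y)=v(|x|,|y|)$. By Lemma \ref{DR}(i) and \eqref{hess}, $\M^+(D^2u)$ equals $r^\alpha Q$ times the left side of \eqref{W}, so it vanishes. Since $p(1)=q(1)$, we have $v_r=v_s$ on $\{r=s\}$. Thus the extension of $u$ by $u(x,y)=u(y,x)$ is a $C^2$ solution outside $E=\{x=0\}\cup\{y=0\}$.

On $(0,\eta/4)$ the function $W$ is bounded and $\rho\ge\eta/2$. Since $2(\log p)'=-W/\rho$, the function $p$ is bounded there, and hence so are $Q=p/\rho$ and $w$. By \eqref{hess}, $|D^2u|\le C|(x,y)|^\alpha$ outside $E$. The set $E$ is a union of two subspaces of codimension $m\ge2$, so $u$ extends to a $C^{1,1}_{\rm loc}$ function on $\R^{2m}$. It satisfies the equation almost everywhere, so it is a viscosity solution. It is nonzero and homogeneous of degree $2+\alpha$.
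\end{proof}

\section{Proofs of Theorems \ref{T4} and \ref{T5}}\label{S5}

The main step is a Liouville theorem for \eqref{ceq} in the special case where $h$ is homogeneous of degree one. We assume this up to the end of Lemma \ref{Liou}.

Put $H(\theta)=h(e^{i\theta})$, so that $H^2+H'^2\le k^2$ almost everywhere. Define the symmetric matrix $N(\theta)$ by
\[
N(\theta)x\cdot x=\frac{H(\theta)|z|^2+\re(e^{i\theta}z^2)}{\sqrt{1-H(\theta)^2}} .
\]
Then $\det N=-1$. In the coordinates \eqref{form}, the boundary of the convex cone $\mathcal K=\{w\le h(\xi)\}$ consists of $0$ and the matrices $e^\tau N(\theta)$.

The form $N(\theta)$ vanishes on the two lines with angles
\[
\varphi_\pm(\theta)=\tfrac12\big(-\theta\pm\arccos(-H(\theta))\big).
\]
Since $|H'|\le k\sqrt{1-H^2}$, both lines rotate clockwise with speed between $(1-k)/2$ and $(1+k)/2$. Each turns by $-\pi$ when $\theta$ increases by $2\pi$. We use them as a moving frame.

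\begin{lemma}\label{frame}
There is a Lipschitz map $G:\R\to SL(2,\R)$, with rows $\ell_1,\ell_2$, such that $G(\theta+2\pi)=-G(\theta)$ and
\begin{equation}\label{G}
Nx\cdot x=2\ell_1(x)\ell_2(x),\qquad G'=\begin{pmatrix}-a&-b_1\\ b_2&a\end{pmatrix}G,
\end{equation}
where $b_1,b_2$ lie between two positive constants. We have $N^{-1}N'=JB$, where $B$ is symmetric, bounded and uniformly positive.

If $H$ is smooth, we can arrange that $b_1=b_2=b$, and then $a\ge0$.
\end{lemma}

\begin{proof}
Factor $N$ as in \eqref{G}, with $\ell_1,\ell_2$ of equal length and depending continuously on $\theta$. Then $(\det G)^2=-\det N=1$, and we order the factors so that $\det G=1$. Consequently $G'G^{-1}$ is traceless. The kernels of $\ell_1,\ell_2$ are the two null lines. Their clockwise rotation gives the bounds on $b_1,b_2$ and the identity $G(\theta+2\pi)=-G(\theta)$.

As quadratic forms, $N'=2(b_2\ell_1^2-b_1\ell_2^2)$. Since $G^{-1}J=JG^T$, it follows that
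\begin{equation}\label{B}
N^{-1}N'=G^{-1}J\diag(2b_2,2b_1)\,G=JB,\qquad B=G^T\diag(2b_2,2b_1)\,G .
\end{equation}

Let $H$ be smooth. Replacing $(\ell_1,\ell_2)$ by $(c\ell_1,c^{-1}\ell_2)$ with $c=(b_2/b_1)^{1/4}$, we obtain $b_1=b_2=b$. Then
\[
N'=2b(\ell_1^2-\ell_2^2),\qquad N''=2b'(\ell_1^2-\ell_2^2)-4ab(\ell_1^2+\ell_2^2)-8b^2\ell_1\ell_2 .
\]
Fix $\theta$ and consider the linear functional $T(M)=\tr\big(G(\theta)^{-T}MG(\theta)^{-1}\big)$. It vanishes on $N(\theta)$ and $N'(\theta)$, which span the tangent plane of $\partial\mathcal K$ at $N(\theta)$. It is negative at the interior point $-I$ of $\mathcal K$. By convexity, $T\le0$ on $\mathcal K$. So $T(N(\cdot))$ has a maximum at $\theta$, and $-8ab=T(N''(\theta))\le0$.
\end{proof}

The next lemma is where convexity removes the dependence on the ellipticity constants.

\begin{lemma}\label{wind}
Let $\mu>0$, let $j\ge1$ be an integer, and let $\psi:\R\to\R^2\setminus\{0\}$ be a $2\pi j$-periodic solution of
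\begin{equation}\label{can}
\psi'=\mu JB\psi
\end{equation}
which has winding number one on $[0,2\pi j]$. Then $\mu\le2$.

If $h(\xi)=-k|\xi|$ with $k>0$, then $\mu\le1/\alpha_P$, and such a solution exists for $\mu=1/\alpha_P$ and $j=1$.
\end{lemma}

\begin{proof}
The argument $\varphi$ of a nonzero solution of \eqref{can} satisfies
\begin{equation}\label{pruf}
\varphi'=\mu\,Be^{i\varphi}\cdot e^{i\varphi}.
\end{equation}
We claim that for $\mu=2$, $\varphi$ increases by at least $2\pi$ on every interval of length $2\pi$. The right side of \eqref{pruf} is strictly increasing in $\mu$. So the claim implies that for $\mu>2$ the increase on $[0,2\pi j]$ exceeds $2\pi j$, and the first assertion follows.

It suffices to prove the claim for smooth $H$. Indeed, mollifying $H$ amounts to averaging rotations of $h$, which preserves $\mathcal H$. The corresponding matrices $B$ converge in $L^1$, so the solutions of \eqref{can} converge uniformly on bounded intervals.

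Let $H$ be smooth and put $y=G\psi$. By \eqref{G} and \eqref{B},
\begin{equation}\label{y}
y'=\begin{pmatrix}-a&-(1+2\mu)b\\(1+2\mu)b&a\end{pmatrix}y .
\end{equation}
Let $g(\theta,\varphi)$ be a continuous choice of the argument of $G(\theta)e^{i\varphi}$. It is strictly increasing in $\varphi$, and it is constant along $\varphi=\varphi_+(\theta)$. Hence
\begin{equation}\label{lift}
g(\theta,\varphi+\pi)=g(\theta+2\pi,\varphi)=g(\theta,\varphi)+\pi .
\end{equation}
Let $\Psi=2g(\theta,\varphi(\theta))$, which is twice the argument of $y$. By \eqref{lift}, the claim says that $\Psi$ increases by at least $6\pi$ on every interval of length $2\pi$. For $\mu=2$, \eqref{y} gives
\begin{equation}\label{Psi}
\Psi'=10b+2a\sin\Psi .
\end{equation}
For $\mu=0$ the solutions of \eqref{can} are the constant vectors. So, by \eqref{lift}, every solution of
\[
\Phi'=2b+2a\sin\Phi
\]
satisfies $\Phi(\theta+2\pi)=\Phi(\theta)+2\pi$.

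Define an increasing homeomorphism $\Gamma$ of $\R$ by
\[
\Gamma(t)=\begin{cases}t,&0\le t\le\pi,\\ \pi+5(t-\pi),&\pi\le t\le2\pi,\end{cases}\qquad\Gamma(t+2\pi)=\Gamma(t)+6\pi .
\]
Since $\sin5t\le5\sin t$ on $[0,\pi]$, we have
\[
\Gamma'(t)\le5,\qquad\Gamma'(t)\sin t\le\sin\Gamma(t)\qquad(t\notin\pi\mathbb Z).
\]
The function $\Phi$ crosses $\pi\mathbb Z$ transversally. As $b>0$ and $a\ge0$, it follows that
\[
(\Gamma\circ\Phi)'\le10b+2a\sin(\Gamma\circ\Phi)
\]
except at isolated points. Thus $\Gamma\circ\Phi$ is a subsolution of \eqref{Psi}. Given $\theta_0$, choose $\Phi$ with $\Gamma(\Phi(\theta_0))=\Psi(\theta_0)$. By comparison,
\[
\Psi(\theta_0+2\pi)\ge\Gamma\big(\Phi(\theta_0)+2\pi\big)=\Psi(\theta_0)+6\pi .
\]
This proves the claim.

Now let $H\equiv-k$. We can take $G(\theta)=G(0)e^{\theta J/2}$. Then $a$ and $b$ are constant, and
\[
b^2-a^2=\det(G'G^{-1})=\frac14,\qquad4b^2=-\det N'=\frac1{1-k^2}.
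\]
The matrix in \eqref{y} has eigenvalues $\pm i\nu$, where $\nu>0$ and
\[
\nu^2=\frac14+\frac{\mu(1+\mu)}{1-k^2}.
\]
So $y$ changes to $-y$, turning by $\pi$, on each interval of length $\pi/\nu$. By \eqref{lift}, $\psi$ is $2\pi j$-periodic with winding number one exactly when $y$ turns by $(2+j)\pi$ on $[0,2\pi j]$. This means $\nu=\frac12+\frac1j$, or
\[
\mu(1+\mu)=(1-k^2)\Big(\frac1j+\frac1{j^2}\Big).
\]
The largest $\mu$ is obtained for $j=1$. Since $1-k^2=4\lambda\Lambda/(\Lambda+\lambda)^2$, it equals $1/\alpha_P$.
\end{proof}

\begin{lemma}\label{Liou}
Let $h\in\mathcal H$ be homogeneous of degree one, and let $u\in C^2(\R^2)$ solve \eqref{ceq}. Suppose that $D^2u$ is nonconstant and has at most polynomial growth.

Then $|D^2u(x)|\ge c|x|^{1/2}$ for large $|x|$, with $c>0$. If $h(\xi)=-k|\xi|$ with $k>0$, then $|D^2u(x)|\ge c|x|^{\alpha_P}$ for large $|x|$.
\end{lemma}

\begin{proof}
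\emph{Step 1: the hodograph equation.} By Lemmas \ref{CF} and \ref{QR}(ii), $f=u_{zz}=P\circ\chi$. The growth assumption shows that $P$ is a polynomial, of some degree $j\ge1$. Near infinity, $P$ is the $j$-th power of a conformal map, so $f$ is a $j$-fold covering there.

The relation $D^2u=e^\tau N(\theta)$ means that
\[
f=\frac{e^{\tau+i\theta}}{2\sqrt{1-H(\theta)^2}} .
\]
The change of variables from $(\tau,\theta)$ to $\log f$ is bi-Lipschitz and preserves orientation. Let $\mathbb T=\R/2\pi j\mathbb Z$. Inverting $f$, we obtain a homeomorphism $Z\in W^{1,2}_{\rm loc}$ from $(\tau_0,\infty)\times\mathbb T$ onto a neighborhood of infinity in $\R^2$, such that
\begin{equation}\label{hod}
D^2u(Z(\tau,\theta))=e^\tau N(\theta).
\end{equation}
As $\tau\to\infty$ we have $|Z|\to\infty$ and $|Z|\le Ce^{C\tau}$, and the loops $Z(\tau,\cdot)$ have winding number one around the origin.

By the chain rule, $d(\nabla u\circ Z)=e^\tau N\,dZ$. The matrix $e^\tau N$ is locally Lipschitz, so we may take the curl in the sense of distributions. This gives $NZ_\theta=N'Z_\tau$, that is,
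\begin{equation}\label{lin}
Z_\tau=\mathcal DZ,\qquad\mathcal D=-B^{-1}J\partial_\theta .
\end{equation}

\emph{Step 2: separation of variables.} With domain $H^1(\mathbb T;\R^2)$, the operator $\mathcal D$ is self-adjoint for the inner product $\int_{\mathbb T}B\psi\cdot\tilde\psi$, and it has compact resolvent. Its graph norm is equivalent to the $H^1$ norm. Its eigenfunctions solve \eqref{can}, so they vanish nowhere.

By \eqref{lin}, the component of $Z(\tau,\cdot)$ in the eigenspace of $\mu$ has the form $e^{\mu\tau}\psi_\mu$. Since $|Z|\le Ce^{C\tau}$, we have $\psi_\mu=0$ for $\mu>C$. The spectrum is discrete, so there is a largest $\mu$ with $\psi_\mu\ne0$. As $Z(\tau,\cdot)\in H^1$ for almost every $\tau$, the expansion shows that
\[
e^{-\mu\tau}Z(\tau,\cdot)\to\psi_\mu\quad\mbox{as }\tau\to\infty
\]
in $H^1(\mathbb T)$, and hence uniformly. Therefore $\mu>0$, the loop $\psi_\mu$ has winding number one, and $|Z|\le Ce^{\mu\tau}$. By \eqref{hod}, $|D^2u(x)|\ge c|x|^{1/\mu}$ for large $|x|$. Lemma \ref{wind} completes the proof.
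\end{proof}

We pass to general $h\in\mathcal H$ by rescaling, as in Simon's proof of the Schauder estimates \cite{Si}. For a $C^2$ solution $u$ of \eqref{ceq} with $f=u_{zz}$, let $P_u$ be its second order Taylor polynomial at $0$, and put
\[
\omega(r)=\max_{\overline B_r}|f-f(0)| .
\]
When $\omega(r)>0$, define
\[
u^r(x)=\frac{(u-P_u)(rx)}{r^2\omega(r)},\qquad h^r(\xi)=\frac{h(f(0)+\omega(r)\xi)-h(f(0))}{\omega(r)} .
\]
Then $h^r\in\mathcal H$, and $u^r$ solves \eqref{ceq} with $h^r$ in place of $h$.

\begin{lemma}\label{cpt}
Let $\alpha>0$ and $R_i\to\infty$. Let $u_i$ solve \eqref{ceq} with $h_i\in\mathcal H$ in $\overline B_{R_ir_i}$, and suppose that
\[
0<\omega_i(tr_i)\le t^\alpha\omega_i(r_i)\quad\mbox{for }1\le t\le R_i .
\]
Then, along a subsequence, $h_i^{r_i}\to h\in\mathcal H$ locally uniformly and $u_i^{r_i}\to u$ in $C^2_{\rm loc}(\R^2)$. The limit solves \eqref{ceq}, $u_{zz}$ is nonconstant, and $|u_{zz}|\le\max(1,|x|^\alpha)$.
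\end{lemma}

\begin{proof}
The functions $(u_i^{r_i})_{zz}$ are quasiregular and bounded by $\max(1,|x|^\alpha)$. They are locally equicontinuous by Lemma \ref{QR}(i), and by the equation so are the full Hessians. This gives the convergence. In the limit, $u_{zz}(0)=0$ and $\max_{\overline B_1}|u_{zz}|=1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T4}}]
Fix $0<\alpha<1/2$.

\emph{Step 1.} We show that, for any $h\in\mathcal H$, an entire $C^2$ solution of \eqref{ceq} with $|f|\le C(1+|x|)^\alpha$ has constant $f$. Suppose not. By Lemma \ref{QR}(ii), $f$ is unbounded, so $\omega(r)\to\infty$. Take $\alpha'\in(\alpha,1/2)$, and let $r_i$ maximize $r^{-\alpha'}\omega(r)$ on $[i,\infty)$. Lemma \ref{cpt} applies with the exponent $\alpha'$. By concavity, $h^{r_i}$ converges to the recession function of $h$, which is homogeneous of degree one. The limiting solution contradicts Lemma \ref{Liou}.

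\emph{Step 2.} We show that there is $C=C(k,\alpha)$ such that
\begin{equation}\label{dec}
\omega(r)\le Cr^\alpha\omega(1)\qquad(0<r\le1)
\end{equation}
for all $h\in\mathcal H$ and all $C^2$ solutions in $\overline B_1$. Otherwise there are $h_i$, $u_i$ and $\rho_i\in(0,1]$ with $\rho_i^{-\alpha}\omega_i(\rho_i)>i\,\omega_i(1)$. Let $r_i$ maximize $r^{-\alpha}\omega_i(r)$ on $[\rho_i,1]$. Then $r_i^{-\alpha}>i$, so Lemma \ref{cpt} applies with $R_i=1/r_i$. The limit contradicts Step 1.

By Lemmas \ref{EK} and \ref{CF}, we may apply \eqref{dec} in each ball $B_{1/8}(x)$ with $x\in B_{1/2}$. Since $h$ is Lipschitz, the oscillation of $f$ controls that of $D^2u$. This gives the estimate in the theorem.

\emph{Step 3: the example.} For $j=0,\pm1$, let
\[
v_j=\Big(\cos\frac{2\pi j}3,\ \sin\frac{2\pi j}3\Big),\qquad A_ju=\Delta u+2u_{v_jv_j}.
\]
Put $\gamma=\arctan2/\arctan3$ and $\zeta=x_1+i\sqrt3\,x_2$. The sector $S=\{|x_2|\le\sqrt3\,x_1\}$ has opening $2\pi/3$, and $|\arg\zeta|\le\arctan3$ in $S$. Define $u=\re\zeta^{2+\gamma}$ in $S$. Then $A_0u=3u_{11}+u_{22}=0$, and
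\[
A_{\pm1}u=2(u_{v_{\pm1}v_{\pm1}}-u_{11})=-3(2+\gamma)(1+\gamma)\re\big((2\pm i)\zeta^\gamma\big).
\]
The right side is nonpositive, because
\[
\big|\arg\big((2\pm i)\zeta^\gamma\big)\big|\le\arctan\tfrac12+\arctan2=\tfrac\pi2 .
\]

On the edge $x_2=\sqrt3\,x_1$, the derivative of $u$ in the normal direction $(-\sqrt3,1)$ is a multiple of $\re(e^{3\pi i/4}\zeta^{1+\gamma})$. It vanishes, because $\arctan2+\arctan3=3\pi/4$. The same holds on the other edge, since $u$ is even in $x_2$. Extend $u$ by rotations through $2\pi/3$, which amounts to even reflection across the edges. The extension is $C^2$ by Lemma \ref{DR}(iii) and homogeneity. These rotations permute the operators $A_j$, so $\max_jA_ju=0$ in $\R^2$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T5}}]
Now $h(\xi)=-k|\xi|$ with $k>0$. Fix a noninteger $\alpha\in(1,\alpha_P)$.

\emph{Step 1.} We claim that \eqref{dec} holds with this $\alpha$, for those $r$ which satisfy $|f(0)|\le2\omega(r)$. Argue by contradiction as in Step 2 above. Since $r_i\ge\rho_i$, we have $|f_i(0)|\le2\omega_i(r_i)$. So the limiting nonlinearity is $-k(|\xi+\xi_0|-|\xi_0|)$ for some $|\xi_0|\le2$. Adding a quadratic polynomial to the limit, we obtain an entire solution of $u_{z\bar z}=-k|u_{zz}|$. Its Hessian is nonconstant and is $O(|x|^\alpha)$ at infinity. This contradicts Lemma \ref{Liou}.

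\emph{Step 2.} By Lemma \ref{EK} and scaling, we may assume that $u\in C^2(\overline B_1)$ and $|f|\le1$. We may also assume that $f\not\equiv0$, so that the zeros of $f$ are isolated. For $x\in B_{1/2}$ with $f(x)\ne0$, let $r(x)$ be the largest $r\le1/2$ such that
\[
|f-f(x)|\le|f(x)|/2\quad\mbox{in }\overline B_r(x).
\]
Then $|f(x)|\le Cr(x)^\alpha$. This is trivial if $r(x)=1/2$, and otherwise it follows from Step 1 centered at $x$.

In $B_{r(x)}(x)$, the function $f/|f(x)|$ takes values in the annulus $\{1/2\le|\xi|\le3/2\}$, where $h$ is smooth. Lemma \ref{EK} and the Schauder estimates therefore give, for each $l\ge0$,
\begin{equation}\label{high}
|D^{2+l}u|\le C_l|f(x)|\,r(x)^{-l}\le C_l\,r(x)^{\alpha-l}\quad\mbox{in }B_{r(x)/2}(x).
\end{equation}
Let $l=\lfloor\alpha\rfloor$, and take two such points $x,x'$ with $r(x')\le r(x)$. If $|x-x'|<r(x)/2$, we use \eqref{high} for $D^{3+l}u$ along the segment joining them. Otherwise we use \eqref{high} for $D^{2+l}u$ at each of the two points. In both cases
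\[
|D^{2+l}u(x)-D^{2+l}u(x')|\le C|x-x'|^{\alpha-l}.
\]
As the excluded points are isolated, $u\in C^{2+\alpha}(B_{1/2})$.

\emph{Step 3: sharpness.} Let $\psi$ be the solution given by Lemma \ref{wind} for $\mu=1/\alpha_P$ and $j=1$. By \eqref{pruf} its argument has positive derivative. So $Z=e^{\mu\tau}\psi(\theta)$ is a diffeomorphism from $\R\times(\R/2\pi\mathbb Z)$ onto $\R^2\setminus\{0\}$.

Define $M(Z)=e^\tau N(\theta)$. This field of symmetric matrices is homogeneous of degree $\alpha_P$. Its rows are curl free, because $NZ_\theta=N'Z_\tau$. Hence $M=D^2u$ for
\[
u(x)=\frac{M(x)x\cdot x}{(1+\alpha_P)(2+\alpha_P)} .
\]
This function is $C^2$ and solves $\M^+(D^2u)=0$ in $\R^2$, and $u_{zz}$ is injective.

Suppose that $u$ is $C^{2+\alpha}$ near $0$ for some $\alpha>\alpha_P$. By homogeneity, $u$ is a polynomial. Then $|u_{zz}|=-u_{z\bar z}/k$ is a homogeneous polynomial which is positive away from $0$, so its degree $\alpha_P$ is even. Thus $u_{zz}$ is an even function, which contradicts its injectivity.
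\end{proof}

\end{document}
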